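\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Local rigidity of higher rank homogeneous foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

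\begin{abstract}
Let $G/\Gamma$ be a compact homogeneous space of a connected Lie group, and let $H\subset G$ be a connected Lie subgroup containing an exponentially mixing copy of $\RR^2$. We prove that every smooth foliation close to the foliation by $H$-orbits is smoothly conjugate to the orbit foliation of a nearby subgroup. The perturbation is not assumed to come from a group action, and the isomorphism type of the subgroup may change. The action of $H$ is locally rigid as well. For semisimple $G$ and irreducible $\Gamma$ this applies to every subgroup of higher real rank. It extends the Katok--Spatzier theorem on orbit foliations, for perturbations that are small with finitely many derivatives, from Anosov actions to partially hyperbolic ones and from abelian groups to arbitrary Lie groups. The proof combines exponential mixing, the \L ojasiewicz inequality and a KAM iteration.
\end{abstract}

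\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Algebraic actions and their orbit foliations}
Let $G$ be a connected Lie group with Lie algebra $\g$, let $\Gamma$ be a cocompact lattice, and put $X=G/\Gamma$. The group acts on $L^2(X)$ by $\pi(g)f(x)=f(g^{-1}x)$. We identify $Y\in\g$ with the vector field $d\pi(Y)$, whose flow is $x\mapsto\exp(-tY)x$. This makes $\g$ a Lie algebra of vector fields and gives a trivialization $TX=X\times\g$. A subalgebra $\h\subset\g$ determines two objects:
\begin{itemize}
\item the \emph{algebraic action} $\alpha_\h$, by left translations, of the simply connected group with Lie algebra $\h$;
\item the \emph{homogeneous foliation} $\F_\h$ by the orbits of this action. Its tangent field is the constant plane $\h$.
\end{itemize}

The \emph{Lyapunov functionals} of an abelian subalgebra $\fa$ are the real parts of the weights of $\ad\fa$ on $\g$. An element $Y$ is \emph{partially hyperbolic} if $\ad Y$ has an eigenvalue off the imaginary axis. We say that $\h$ has \emph{higher rank} if it contains an abelian subalgebra with two linearly independent Lyapunov functionals.

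\begin{definition}\label{de:EM}
An \emph{exponentially mixing plane} is a two-dimensional abelian subalgebra $\fa\subset\g$ for which there are $C,\gamma>0$ and an integer $s\ge1$ with
\[
|\langle\pi(\exp V)f_1,f_2\rangle|\le Ce^{-\gamma|V|}\norm{f_1}_s\norm{f_2}_s
\]
for all $V\in\fa$ and all smooth $f_1,f_2$ of mean zero. Here $\norm{\cdot}_s$ is the Sobolev norm of order $s$.
\end{definition}

If $G$ is semisimple with finite center and no compact factors and $\Gamma$ is irreducible, then every higher rank subalgebra contains such a plane (Section \ref{sec:cor}). The twisted symmetric space examples of \cite{W1} give further cases: there any plane in a split Cartan subalgebra of the semisimple part is exponentially mixing \cite[\S2.2]{W1}.

\subsection{Rigidity of foliations and related notions}
The $C^\ell$ distance between two foliations of the same dimension is the $C^\ell$ distance between their tangent fields.

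\begin{definition}
The foliation $\F_\h$ is $C^{\infty,\ell,\infty}$ \emph{locally rigid} if for every $\varepsilon>0$ each $C^\infty$ foliation $\F$ that is sufficiently $C^\ell$ close to $\F_\h$ has the form
\[
\F=\varphi(\F_{\h'}),
\]
where $\varphi$ is a $C^\infty$ diffeomorphism $\varepsilon$-close to the identity in $C^1$, and $\h'$ is a subalgebra $\varepsilon$-close to $\h$. It is \emph{strongly} locally rigid if one can always take $\h'=\h$.
\end{definition}

A smooth action of the simply connected group with Lie algebra $\h$ is the same as a homomorphism $\beta:\h\to\mathrm{Vect}(X)$. The action $\alpha_\h$ is $C^{\infty,\ell,\infty}$ \emph{locally rigid} if every such $\beta$ that is sufficiently $C^\ell$ close to the inclusion equals $\varphi_*\lambda$. Here $\varphi$ is as above and $\lambda:\h\to\g$ is a homomorphism $\varepsilon$-close to the inclusion.

\subsection{History and motivation}
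The local rigidity theory of higher rank abelian actions was built on a theorem about foliations. Katok and Spatzier \cite{KS97} proved that the orbit foliation of a standard Anosov action with semisimple linear part is locally rigid. They deduced from it the rigidity of the action, and also that of cocompact lattices acting on flag manifolds, where Kanai \cite{Ka} had obtained the first cases. The argument relies on structural stability, which supplies a continuous conjugacy of foliations.

Later work removed the Anosov hypothesis for \emph{actions}. Damjanovi\'c and Katok treated toral automorphisms by a KAM method \cite{DK1} and restrictions of Weyl chamber flows by a geometric method \cite{DK2}. Vinhage and Wang \cite{VW} developed the geometric method further. Wang \cite{W1} established local rigidity for higher rank partially hyperbolic abelian actions on symmetric space examples, twisted examples and nilmanifolds; see also \cite{SY}, and \cite{W2} for actions with less hyperbolicity. Among nonabelian groups, Fisher and Margulis \cite{FM} treated semisimple groups whose simple factors all have higher rank, and their lattices.

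All these later results assume that the perturbation is an action of the same group. The foliation theorem has, to our knowledge, not been extended beyond the normally hyperbolic setting of \cite{KS97} and the weak stable foliations related to it. There is a general criterion of Hamilton \cite{Ha} for the stability of a foliation, used for instance in \cite{EN}. It requires the first leafwise cohomology with normal coefficients to vanish, and this fails when $\h$ has nontrivial deformations in $\g$.

The question we answer is whether higher rank rigidity is a property of the orbit foliation itself. It is a stronger requirement than rigidity of the action, because the acting group has to be recovered from the perturbed foliation, and it need not be the group one started with. For example, in $\mathfrak{sl}(4,\RR)$ let
\[
\h_t=\mathrm{span}\{\mathrm{diag}(1+t,1-t,-1,-1),\ \mathrm{diag}(0,0,1,-1),\ E_{12}\}.
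\]
Then $\h_0$ is abelian of higher rank, while $\h_t$ is not even unimodular for $t\ne0$.

\subsection{Results of the paper}
No assumption is made on the structure of $\h$ beyond the presence of one plane.

\begin{theorem}\label{th:fol}
Let $G$ be a connected Lie group, $\Gamma$ a cocompact lattice, and $\h\subset\g$ a subalgebra containing an exponentially mixing plane. Then $\F_\h$ is $C^{\infty,\ell,\infty}$ locally rigid for some $\ell$.

Moreover, let $L\subset G$ be a compact subgroup normalizing $\h$. Then $\ell$ can be chosen so that, for $L$-invariant perturbations, $\varphi$ commutes with $L$ and $\h'$ is normalized by $L$.
\end{theorem}

The second statement allows one to pass to double coset spaces $L\backslash G/\Gamma$. The same proof applies to actions.

\begin{theorem}\label{th:act}
Under the hypothesis of Theorem \ref{th:fol}, the action $\alpha_\h$ is $C^{\infty,\ell,\infty}$ locally rigid for some $\ell$.
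\end{theorem}

In the next two statements $G$ is semisimple with finite center and without compact factors, and $\Gamma$ is irreducible and cocompact.

\begin{corollary}\label{cor:ss}
Let $\h\subset\g$ be any subalgebra of higher rank.
\begin{enumerate}
\item Both $\F_\h$ and $\alpha_\h$ are $C^{\infty,\ell,\infty}$ locally rigid for some $\ell$.
\item If $\h$ is semisimple, or contains a Cartan subalgebra of $\g$, then $\F_\h$ is strongly locally rigid.
\item If $\h\cong\RR^k$ and all its nonzero elements are partially hyperbolic, then every smooth foliation $C^\ell$ close to $\F_\h$ is the orbit foliation of an $\RR^k$ action that is smoothly conjugate to an algebraic one.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:lat}
Suppose that $G=KAN$ has real rank at least two, and let $H$ be a closed subgroup containing $AN$. There is $\ell$ with the following property. Every smooth action of $\Gamma$ on the compact manifold $H\backslash G$ that is sufficiently $C^\ell$ close to the standard one on a finite generating set is smoothly conjugate to the standard action on $H'\backslash G$, for a closed subgroup $H'$ whose Lie algebra is close to that of $H$.
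\end{corollary}

For parabolic $H$ this is known from \cite{KS97}. The corollary also covers the isometric extensions of boundary actions, such as the action on $K=AN\backslash G$, or that of a lattice in $SL(n,\CC)$, $n\ge3$, on the sphere of real rays in $\CC^n$.

\begin{remark}
The rank hypothesis cannot be dropped. The weak stable foliation of a hyperbolic surface deforms nontrivially with the hyperbolic structure \cite{Gh}.

For abelian $\h$ on the spaces of \cite{W1}, Theorem \ref{th:act} is due to Wang. We do not treat the discrete abelian actions of that paper. As in \cite{DK1,W1}, we need closeness of finitely many derivatives, whereas \cite{KS97,FM} allow $C^1$ small perturbations in the cases they cover.
\end{remark}

\subsection{Proof strategy}
We conjugate the perturbed tangent field closer and closer to a constant plane. Three difficulties arise.

First, the constant plane reached at a finite stage is only approximately a subalgebra, and the variety of subalgebras may be singular at $\h$. So there is no complex in which to linearize. We replace the plane by an exact subalgebra given by the \L ojasiewicz inequality. The resulting error is much larger than quadratic, but it is still superlinear, and that is enough.

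Second, the nearby subalgebras need not contain commuting pairs close to the original one. We show that each of them contains a plane which lies in a nilpotent subalgebra and mixes at a rate independent of the subalgebra.

Third, nearby subalgebras can have arbitrarily small nonzero Lyapunov exponents. A fixed splitting of $\g$ would then give only a finitely differentiable conjugacy. We therefore prove a linear estimate whose \emph{exponents} are uniform over all nearby subalgebras, and obtain its \emph{constants} by compactness, separately for each degree of accuracy.

Several ingredients come from earlier work. Solving a cocycle equation along rays and comparing the solutions from different rays is the method of Katok and Spatzier \cite{KS94}. The use of an elliptic operator to combine directional estimates is standard in this subject. From \cite{W1} we take the idea of allowing the algebraic model to satisfy its relations only approximately, and of running the iteration with a superlinear gain. The linearization of the Frobenius condition is as in \cite{Ha}, and the Newton scheme is of the Moser--Zehnder type \cite{Ze}.

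\subsection{Outline of this paper}
Section \ref{sec:pre} collects standard facts. Section \ref{sec:planes} constructs mixing planes in all nearby subalgebras. Section \ref{sec:lin} solves the almost cocycle equation. Section \ref{sec:kam} proves Theorems \ref{th:fol} and \ref{th:act}, and Section \ref{sec:cor} proves the corollaries.

\section{Preliminaries on unitary representation theory}\label{sec:pre}

\subsection{Sobolev spaces and elliptic regularity}
Let $d=\dim G$. Fix an $\Ad L$-invariant inner product on $\g$, where $L$ is the group in Theorem \ref{th:fol}, possibly trivial. Let $\Delta$ be minus the sum of the squares of an orthonormal basis. For $k\in\RR$ put
\[
\norm{f}_k=\norm{(1+\Delta)^{k/2}f},\qquad \norm{\cdot}=\norm{\cdot}_{L^2},
\]
and write $H^k$ for the corresponding space. These norms are log-convex in $k$. For $N\ge1$ let $\Pi_N$ be the spectral projection of $\Delta$ onto $[0,N^2]$. For integers $k\ge0$,
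\begin{equation}\label{eq:sob}
\norm{\Pi_Nf}_k\le(2N)^k\norm f,\qquad
\norm{f-\Pi_Nf}\le N^{-k}\norm f_k,\qquad
\norm f_{C^k}\le C_k\norm f_{k+d}.
\end{equation}
We have $Y\pi(g)=\pi(g)\,\Ad(g^{-1})Y$. Since $G$ is unimodular, $\norm{\Ad g}\ge1$ for every $g$. Hence
\begin{equation}\label{eq:dist}
\norm{\pi(g)f}_k\le C_k\norm{\Ad g^{-1}}^k\norm f_k,\qquad
\norm{\pi(g)f}_{-k}\le C_k\norm{\Ad g}^k\norm f_{-k}.
\end{equation}

If $Y_1,\dots,Y_d$ is any basis of $\g$ and $m$ is a positive multiple of $4$, then $Q=1+\sum_iY_i^m$ is elliptic and self-adjoint, and $Q\ge1$. So $Q^{-1}:H^k\to H^{k+m}$ is bounded for every $k$.

For functions with values in a Euclidean space $E$ these operators act coordinatewise. We write $C_0^\infty(X,E)$ for the smooth functions of mean zero.

\subsection{Useful results}
We quote three theorems. The first follows from the strong spectral gap \cite{KeS} and the decay estimates of \cite{KS94,KM}; see also \cite[\S2.2]{W1}.

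\begin{theorem}\label{th:decay}
Let $G$ be semisimple with finite center and no compact factors, and let $\Gamma$ be irreducible and cocompact. There are $C,\gamma,s>0$ such that
\[
|\langle\pi(g)f_1,f_2\rangle|\le C\norm{\Ad g}^{-\gamma}\norm{f_1}_s\norm{f_2}_s
\]
for all $g\in G$ and all smooth $f_1,f_2$ of mean zero.
\end{theorem}

\begin{theorem}[\L ojasiewicz \cite{Lo}]\label{th:loj}
Let $F$ be a polynomial map between Euclidean spaces with nonempty zero set $\mathcal Z$, and let $B$ be a compact set. There are $C>0$ and $\theta_0\in(0,1]$ such that $\mathrm{dist}(x,\mathcal Z)\le C|F(x)|^{\theta_0}$ for all $x\in B$.
\end{theorem}

\begin{theorem}[Richardson \cite{Ri}]\label{th:rich}
If $H^1(\h,\g/\h)=0$, then every subalgebra close to $\h$ is conjugate to $\h$ by an element of $G$ close to the identity.
\end{theorem}

\section{Mixing planes in nearby subalgebras}\label{sec:planes}

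\subsection{Notations}
From now on we fix $\h$, an exponentially mixing plane $\fa\subset\h$, and the constants $\gamma,s$ of Definition \ref{de:EM}. Neighborhoods of a subalgebra are taken in the set of subalgebras of the same dimension. This is a compact subset of a Grassmannian.

\begin{definition}
A \emph{frame of rate $\gamma'>0$} in a subalgebra $\h_1$ is a linear map $j:\fa\to\h_1$ whose image lies in a nilpotent subalgebra and which satisfies, for some $C$,
\[
\norm{\pi(\exp jV)f}_{-s}\le Ce^{-\gamma'|V|}\norm f_s,\qquad V\in\fa,\ f\in C_0^\infty(X).
\]
\end{definition}

The inclusion of $\fa$ is a frame of rate $\gamma$ in $\h$. By \eqref{eq:dist}, a conjugate of a frame is a frame of the same rate.

Given a frame, decompose $\g_\CC$ into generalized weight spaces of the nilpotent subalgebra. Group together the weights $w$ with the same functional $\psi=\mathrm{Re}\,w\circ j\in\fa^*$. This gives the \emph{Lyapunov decomposition}
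\[
\g=\bigoplus_\psi\g_\psi,\qquad[\g_\psi,\g_{\psi'}]\subset\g_{\psi+\psi'},\qquad j(\fa)\subset\g_0 .
\]
The eigenvalues of $\ad jV$ on $\g_\psi$ have real part $\psi(V)$. Hence for every $\eta>0$,
\begin{equation}\label{eq:growth}
\norm{\Ad(\exp jV)|_{\g_\psi}}\le C_\eta e^{\psi(V)+\eta|V|},\qquad V\in\fa.
\end{equation}

\subsection{Perturbation of a frame}
The first lemma says that mixing depends only on the growth of the adjoint action.

\begin{lemma}\label{le:robust}
Let $j$ be a frame of rate $\gamma'$ and let $\eta>0$. Suppose that $g\in G$ and $V\in\fa$ are such that $\Ad g$ preserves every $\g_\psi$ and
\[
\norm{\Ad g^{-1}|_{\g_\psi}}\le Ae^{-\psi(V)+\eta|V|}\quad\text{for all }\psi.
\]
Then $\norm{\pi(g)f}_{-s}\le C_\eta A^se^{-(\gamma'-2s\eta)|V|}\norm f_s$ for $f\in C_0^\infty(X)$.
\end{lemma}

\begin{proof}
Write $g=\exp(jV)g_1$. By \eqref{eq:growth}, the map $\Ad g_1^{-1}=\Ad g^{-1}\Ad(\exp jV)$ has norm at most $C_\eta Ae^{2\eta|V|}$. Apply the definition of a frame to $\pi(g_1)f$ and use \eqref{eq:dist}.
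\end{proof}

\begin{lemma}\label{le:pert}
Let $j$ be a frame in $\h_1$ and let $\eta>0$. There are a neighborhood of $\h_1$ and a constant $C$ with the following property. Every subalgebra in the neighborhood is conjugate, by an element of a fixed compact subset of $G$, to a subalgebra $\h_*$ such that:
\begin{enumerate}
\item $\h_*=\bigoplus_\psi(\h_*\cap\g_\psi)$;
\item there is a linear map $j_*:\fa\to\h_*\cap\g_0$ of norm at most $C$ with
\[
\norm{\Ad(\exp j_*V)|_{\g_\psi}}\le Ce^{\psi(V)+\eta|V|}\quad\text{for all $V\in\fa$ and all }\psi.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $V_0\in\fa$ at which the functionals $\psi$ take distinct values, and put $Y_0=jV_0$. Then $\ad Y_0$ is invertible on $\bigoplus_{\psi\ne0}\g_\psi$. So the map $G\times\g_0\to\g$, $(k,Y)\mapsto\Ad(k)Y$, is a submersion at $(e,Y_0)$.

A subalgebra near $\h_1$ contains an element near $Y_0$. After conjugation by an element near $e$, it therefore contains an element $Y'\in\g_0$ near $Y_0$. Call the conjugated subalgebra $\h_*$. The operator $\ad Y'$ preserves each $\g_\psi$, and its spectra on these subspaces are disjoint. The projections $p_\psi:\g\to\g_\psi$ are thus polynomials in $\ad Y'$, and they preserve $\h_*$. This proves (1).

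Let $j_*$ be the composition of $j$, the orthogonal projection onto $\h_*$, and $p_0$. It takes values in $\h_*\cap\g_0$, and it is as close to $j$ as we wish. If a matrix satisfies $\norm{e^{tA}}\le Ce^{at}$ for $t\ge0$, then Gronwall's inequality gives $\norm{e^{t(A+B)}}\le Ce^{(a+C\norm B)t}$. Apply this to $\ad jV$ and $\ad j_*V$ on $\g_\psi$, for unit vectors $V$, using \eqref{eq:growth} with $\eta/2$. This proves (2).
\end{proof}

\subsection{Frames of uniform rate}
The image of $j_*$ need not lie in a nilpotent subalgebra. The next result corrects it. The correction may be very large, but it does not damage the rate.

\begin{proposition}\label{po:frames}
There are a neighborhood $\mathcal N$ of $\h$ and a constant $c_0$ such that every $\h_1\in\mathcal N$ has a frame of rate $\gamma/2$ whose Lyapunov functionals satisfy $|\psi(V)|\le c_0|V|$.
\end{proposition}

\begin{proof}
Let $\g=\bigoplus\g_\chi$ be the Lyapunov decomposition of $\fa$. Apply Lemma \ref{le:pert} to the inclusion $\fa\subset\h$ with $\eta=\gamma/(8s)$, and let $\mathcal N$ be the resulting neighborhood. After a conjugation we may assume that $\h_1$ satisfies (1) and (2). By (2), the eigenvalues of $\ad j_*V$ on $\g_\chi$ have real parts within $\eta|V|$ of $\chi(V)$.

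Let $\fc=\h_1\cap\g_0$. Let $\mathfrak r$ be the radical of $\fc$, and let $\mathfrak n$ be a Cartan subalgebra of $\mathfrak r$. Then $\mathfrak r=\mathfrak n+[\mathfrak r,\mathfrak r]$, and the Levi decomposition gives $\fc=\mathfrak n+[\fc,\fc]$. Choose a linear map $j:\fa\to\mathfrak n$ with
\[
jV\equiv j_*V\pmod{[\fc,\fc]}.
\]

Let $W$ be an irreducible subquotient of the $\fc$-module $\g_\chi\otimes\CC$. By Lie's theorem the radical acts on $W$ by scalars. Also $jV$ and $j_*V$ have the same trace on $W$. So the scalar by which $jV$ acts is the average of the eigenvalues of $j_*V$ on $W$. It follows that all eigenvalues of $\ad jV$ on $\g_\chi$ have real parts within $\eta|V|$ of $\chi(V)$.

This gives the bound on the Lyapunov functionals of $j$, with $c_0=\max_\chi\norm\chi+\eta$. It also gives
\[
\norm{\Ad(\exp(-jV))|_{\g_\chi}}\le Ce^{-\chi(V)+2\eta|V|},
\]
where $C$ depends on $j$. By Lemma \ref{le:robust}, $j$ is a frame of rate $\gamma-4s\eta=\gamma/2$.
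\end{proof}

\section{The almost cocycle equation}\label{sec:lin}

\subsection{Notations}
Fix a compact neighborhood $\mathcal K\subset\mathcal N$ of $\h$. Let $\h_*\in\mathcal K$, and let $E$ be one of the $\h_*$-modules $\g$ and $\g/\h_*$, with the norm induced from $\g$. An element $U\in\h_*$ acts on $C_0^\infty(X,E)$ by
\[
D_Uu=Uu+\ad_Uu .
\]
This operator generates the group $\tau_t^U=\pi(\exp tU)\otimes\Ad(\exp tU)$. A \emph{cochain} is a linear map $f:\h_*\to C_0^\infty(X,E)$. Its norms are taken as suprema over unit vectors of $\h_*$. The differentials are
\[
(\delta u)(U)=D_Uu,\qquad(\delta f)(U,W)=D_Uf(W)-D_Wf(U)-f([U,W]).
\]

For $W_t=e^{-t\ad U}W$ we have $\tau_t^UD_{W_t}=D_W\tau_t^U$, and therefore
\begin{equation}\label{eq:cartan}
\begin{split}
\frac d{dt}\,\tau_t^Uf(W_t)&=\tau_t^U\big(D_Uf(W_t)-f([U,W_t])\big)\\
&=D_W\tau_t^Uf(U)+\tau_t^U(\delta f)(U,W_t).
\end{split}
\end{equation}

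\subsection{Main result}
A cochain of frequency $M$ that is nearly a cocycle is nearly the coboundary of a function of slightly higher frequency.

\begin{proposition}\label{po:lin}
There are $\theta\in(0,1)$ and $\sigma>0$, depending only on $\gamma$, $s$ and $c_0$, with the following property. For all $\kappa\in(1,2]$ and $p\ge1$ there are an integer $m$ and constants $C_i$ such that the following holds.

Let $\h_*\in\mathcal K$, $M\ge2$ and $N=M^\kappa$. Let $f$ be a cochain with
\[
\norm f_i\le M^i\quad(0\le i\le m),\qquad\norm{\delta f}\le M^{-p}.
\]
Then there is $u\in C_0^\infty(X,E)$ with
\[
\norm u_i\le C_iN^{i+\sigma}\quad(i\ge0),\qquad\norm{f-\delta u}\le C_0N^\sigma M^{-\theta p}.
\]
\end{proposition}

It is essential that $\theta$ and $\sigma$ do not depend on $\kappa$ and $p$.

\subsection{Basic ideas}
We first solve the equation on the neutral part of $\h_*$, one Lyapunov component $E_\mu$ of $E$ at a time. Every ray in $\fa$ on which $\mu\le0$ gives an approximate solution. That solution is regular along $\g_\psi$ if $\psi\ge0$ on the ray. Since $\fa$ is a plane, such a ray exists for every $\psi$. Mixing shows that all these solutions nearly agree, so they are regular in all directions. Finally, the cocycle relation carries the equation from the neutral part to all of $\h_*$.

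\subsection{Proof of Proposition \ref{po:lin}}
Fix $\kappa$ and $p$. Choose $\eta>0$ and a multiple $m$ of $4$ with
\begin{equation}\label{eq:eta}
\eta\le\min\Big\{1,\ \frac\gamma{16s},\ \frac{\kappa-1}{2p}\Big\},\qquad
m\ge\max\Big\{s+2,\ \frac{2p}{\kappa-1}\Big\}.
\end{equation}
By compactness of $\mathcal K$, it suffices to prove the estimates for $\h_*$ in a neighborhood of a given $\h_1\in\mathcal K$. The constants may depend on $\h_1$, but the exponents may not.

Take a frame of $\h_1$ as in Proposition \ref{po:frames}, with Lyapunov decomposition $\g=\bigoplus\g_\psi$. Apply Lemma \ref{le:pert} to it with the above $\eta$. Conjugation by $k\in G$ induces an isomorphism of cochain complexes through $\pi(k)\otimes\Ad k$. For $k$ in a compact set it changes each Sobolev norm by a bounded factor. So we may assume that $\h_*$ satisfies (1) and (2) of that lemma.

Put $\fc=\h_*\cap\g_0$, and let $E_\mu$ be the image of $\g_\mu$ in $E$. Then $E=\bigoplus E_\mu$ with uniformly bounded projections. The subalgebra $\fc$ preserves each $E_\mu$, and the bound (2) holds on $E_\mu$.

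Put $T=p\log M$, so that $e^{-T}=M^{-p}$. We use the following conventions.
\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $\h_1,\kappa,p$, but not on $\h_*$, $M$ or $f$.
\item $a\preceq b$ means $a\lesssim N^{\sigma'}b$, where $\sigma'$ depends only on $s$.
\item A quantity is \emph{small} if it is $\preceq e^{-\theta'T}$, where $\theta'>0$ depends only on $\gamma,s,c_0$.
\end{itemize}
By \eqref{eq:eta}, $T\preceq1$ and $e^{\eta T}\preceq1$. Also $\norm f_{s+2}\preceq1$.

Throughout, $V,V'$ denote unit vectors of $\fa$, and $U=j_*V$, $U'=j_*V'$. Suppose that $\langle V,V'\rangle\ge0$ and $t,t'\ge0$. The vector $Z=tV+t'V'$ satisfies $|Z|\ge\max(t,t')$. For $g=\exp(t'U')\exp(tU)$, Lemma \ref{le:pert} gives
\[
\norm{\Ad g^{-1}|_{\g_\psi}}\lesssim e^{-\psi(Z)+2\eta|Z|}.
\]
Since $\gamma/2-4s\eta\ge\gamma/4$, Lemma \ref{le:robust} yields
\begin{equation}\label{eq:joint}
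\norm{\pi(\exp t'U'\exp tU)\xi}_{-s}\lesssim e^{-\gamma\max(t,t')/4}\norm\xi_s,\qquad\xi\in C_0^\infty(X).
\end{equation}

\medskip
\noindent\emph{Step 1: Solutions along rays.}
Fix $\mu$, and let $f_\mu$ be the $E_\mu$-component of $f|_\fc$. It is a cochain of $\fc$ with $\norm{\delta f_\mu}\lesssim e^{-T}$. Let $S_\mu$ be the set of unit vectors $V$ with $\mu(V)\le0$. It is a closed half circle or the whole circle.

For $V\in S_\mu$ and $t\ge0$, the operators $\Ad(\exp tU)$ on $E_\mu$ and $e^{-t\ad U}$ on $\fc$ have norm $\lesssim e^{\eta t}$. Define
\[
u_V=-\int_0^T\tau_t^Uf_\mu(U)\,dt .
\]
Then $\norm{u_V}\preceq1$. Integrating \eqref{eq:cartan} gives, for $W\in\fc$ of bounded norm,
\begin{equation}\label{eq:ray}
D_Wu_V=f_\mu(W)-\tau_T^Uf_\mu(e^{-T\ad U}W)+r_V(W),\qquad\norm{r_V(W)}\preceq e^{-T}.
\end{equation}
By \eqref{eq:joint}, the middle term is small in $H^{-s}$. Hence
\begin{equation}\label{eq:ray2}
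\norm{f_\mu(W)-D_Wu_V}_{-s}\quad\text{is small.}
\end{equation}

\medskip
\noindent\emph{Step 2: We show that $\norm{u_V-u_{V'}}_{-s}$ is small for all $V,V'\in S_\mu$.}
Suppose first that $\langle V,V'\rangle\ge0$. Insert \eqref{eq:ray}, with $W=U'$, into the identity
\[
\tau_T^{U'}u_V-u_V=\int_0^T\tau_t^{U'}D_{U'}u_V\,dt .
\]
The term $f_\mu(U')$ contributes $-u_{V'}$, and we obtain
\[
\begin{split}
u_V-u_{V'}={}&-\int_0^T\tau_T^{U'}\tau_t^Uf_\mu(U)\,dt
+\int_0^T\tau_t^{U'}\tau_T^Uf_\mu(e^{-T\ad U}U')\,dt\\
&-\int_0^T\tau_t^{U'}r_V(U')\,dt .
\end{split}
\]
The last integral has norm $\preceq e^{-T}$. In each of the first two, one of the two times equals $T$, and the matrix factors are $\lesssim e^{3\eta T}\preceq1$. By \eqref{eq:joint} both are small in $H^{-s}$.

For general $V,V'\in S_\mu$, take the midpoint of an arc of length at most $\pi$ that joins them in $S_\mu$, and apply the above twice.

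\medskip
\noindent\emph{Step 3: Construction of $u$.}
Fix a basis $Y_1,\dots,Y_d$ of $\g$ with $Y_i\in\g_{\psi_i}$. Two closed half circles always meet, so there is $V_i\in S_\mu$ with $\psi_i(V_i)\ge0$. Write $u_i=u_{V_i}$ and $U_i=j_*V_i$.

For $t\ge0$ we have $|\Ad(\exp(-tU_i))Y_i|\lesssim e^{\eta t}$. Moving $Y_i^m$ past $\pi(\exp tU_i)$ and using \eqref{eq:eta}, we get
\[
\norm{Y_i^mu_i}\preceq e^{m\eta T}\norm f_m\lesssim M^{m(\kappa+1)/2}\le N^me^{-T}.
\]
With $Q=1+\sum Y_i^m$, write
\[
u_1=Q^{-1}\Big(u_1+\sum_iY_i^mu_i\Big)+\sum_iQ^{-1}Y_i^m(u_1-u_i).
\]
The first term has $H^m$ norm $\preceq N^me^{-T}$. The second is small in $H^{-s}$ by Step 2, because $Q^{-1}Y_i^m$ is bounded on $H^{-s}$. By \eqref{eq:sob}, $u_1-\Pi_Nu_1$ is small in $H^{-s}$.

Let $u$ be the sum over $\mu$ of the functions $\Pi_Nu_1$. By \eqref{eq:sob}, it satisfies the required bounds on $\norm u_i$. Put $\omega=f-\delta u$. Then $\delta\omega=\delta f$ and
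\begin{equation}\label{eq:omega}
\norm\omega_{s+2}\preceq1.
\end{equation}
By \eqref{eq:ray2}, $\omega(W)$ is small in $H^{-s-1}$ for $W\in\fc$ of bounded norm.

\medskip
\noindent\emph{Step 4: We show that $\omega$ is small on all of $\h_*$.}
Let $\omega_\mu$ be the $E_\mu$-component of $\omega$, and let $W\in\h_*\cap\g_\nu$ be a unit vector. Choose a unit vector $V$ with $\mu(V)\le\nu(V)$. For every $W'\in\h_*$,
\[
D_U\omega(W')-\omega([U,W'])=D_{W'}\omega(U)+(\delta f)(U,W').
\]
Since $U\in\fc$, Step 3 shows that the right side has $H^{-s-2}$ norm $\preceq e^{-\theta'T}|W'|$, for some $\theta'\in(0,1)$ depending only on $\gamma,s,c_0$. The operator $D_U$ preserves the splitting of $E$, so the same bound holds for the left side with $\omega_\mu$ in place of $\omega$.

Put $W_t=e^{-t\ad U}W$. For $S\ge0$, the first equality in \eqref{eq:cartan} gives
\[
\omega_\mu(W)=\tau_S^U\omega_\mu(W_S)-\int_0^S\tau_t^U\big(D_U\omega_\mu(W_t)-\omega_\mu([U,W_t])\big)\,dt .
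\]
By the choice of $V$,
\[
|W_t|\,\norm{\Ad(\exp tU)|_{E_\mu}}\lesssim e^{2\eta t}.
\]
By \eqref{eq:joint} and \eqref{eq:omega}, the first term therefore has $H^{-s}$ norm $\preceq e^{-\gamma S/8}$. By \eqref{eq:dist}, the integral has $H^{-s-2}$ norm $\preceq e^{c_1S-\theta'T}$, where $c_1=(s+2)(c_0+1)+3$.

Take $S=\theta'T/(2c_1)$. Then $\omega_\mu(W)$ is small in $H^{-s-2}$. Summing over $\mu$ and $\nu$, we see that $\norm\omega_{-s-2}$ is small. Finally,
\[
\norm\omega^2\le\norm\omega_{-s-2}\norm\omega_{s+2},
\]
so $\norm\omega$ is small by \eqref{eq:omega}. This proves the proposition. \qed

\section{Proof of Theorems \ref{th:fol} and \ref{th:act}}\label{sec:kam}

\subsection{Basic notations}
We prove the two theorems together. Let $\iota:\h\to\g$ be the inclusion. In the \emph{foliation case}, let $\varpi:\g\to\h$ be the orthogonal projection. In the \emph{action case}, let $\varpi=0$ and let $L$ be trivial. In both cases put
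\[
\fq=\ker\varpi,\qquad\mathcal V=\iota+\Hom(\h,\fq).
\]

The perturbation is a smooth map $\beta:X\to\mathcal V$ close to $\iota$. In the foliation case $\beta(x)$ parametrizes the tangent plane at $x$ as a graph over $\h$. In both cases $\beta U$ is a vector field for each $U\in\h$. The perturbation satisfies $\I(\beta)=0$, where
\[
\I(\beta)(U,W)=\begin{cases}
(1-\beta\varpi)[\beta U,\beta W]&\text{in the foliation case},\\
[\beta U,\beta W]-\beta[U,W]&\text{in the action case}.
\end{cases}
\]
In the first case $1-\beta\varpi$ is the projection onto $\fq$ along $\beta(\h)$, so this is the Frobenius condition.

The group $L$ acts on vector fields and on maps $X\to\mathcal V$, through left translation and $\Ad$. We assume that $\beta$ is $L$-invariant.

In the trivialization of $TX$, the operator $\I$ is a polynomial in $\beta$ and its first derivatives along $\g$, with constant coefficients. Thus for a constant $\lambda\in\mathcal V$ near $\iota$, and $e:X\to\Hom(\h,\fq)$ with $\norm e_{C^1}\le1$,
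\begin{equation}\label{eq:expand}
\I(\lambda+e)=\I(\lambda)+\I'_\lambda e+O(\norm e_{C^1}^2).
\end{equation}
Here $\I'_\lambda$ is a first order operator with constant coefficients, which depend polynomially on $\lambda$. In particular it preserves functions of mean zero.

Suppose that $\lambda_*\in\mathcal V$ is near $\iota$ and $\I(\lambda_*)=0$. Then $\h_*=\lambda_*(\h)$ is a subalgebra in $\mathcal K$. Identify $\h$ with $\h_*$ by $\lambda_*$. Identify $\fq$ with $E=\g/\h_*$ in the foliation case, and with $E=\g$ in the action case. Then
\begin{equation}\label{eq:ident}
(\delta u)(U)=(1-\lambda_*\varpi)[\lambda_*U,u],\qquad\I'_{\lambda_*}=\delta\ \text{ on cochains.}
\end{equation}
Indeed, in the foliation case
\[
(\I'_{\lambda_*}e)(U,W)=(1-\lambda_*\varpi)\big([\lambda_*U,eW]-[\lambda_*W,eU]\big)-e\big(\varpi[\lambda_*U,\lambda_*W]\big),
\]
and $\varpi[\lambda_*U,\lambda_*W]$ is the bracket of $\h_*$ transported to $\h$. The action case is immediate.

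\subsection{The perturbation under a change of coordinates}
For $v:X\to\g$ small in $C^1$, the map
\[
\varphi_v(x)=\exp(-v(x))x
\]
is a diffeomorphism. Let $\beta_v$ be the perturbation pulled back by $\varphi_v$. In the action case $\beta_v=\varphi_v^*\beta$. In the foliation case $\beta_v=(\varphi_v^*\beta)(\varpi\varphi_v^*\beta)^{-1}$. Then $\I(\beta_v)=0$. Put
\[
\lambda_v=\int_X\beta_v,\qquad e_v=\beta_v-\lambda_v .
\]
We want to find $v$ with $e_v=0$.

Let $Dv$ denote the first derivatives of $v$ along a basis of $\g$. In the trivialization of $TX$,
\[
D\varphi_v=J(v,Dv),\qquad\frac d{dt}\Big|_{t=0}\varphi_{v+tw}=A(v)w,
\]
where $J$ and $A$ are fixed smooth matrix functions with $J(0,0)=A(0)=I$. Consequently
\begin{equation}\label{eq:Phi}
\beta_v(x)=\Phi\big(v(x),Dv(x),\beta(\varphi_v(x))\big)
\end{equation}
for a fixed smooth function $\Phi$.

Given a vector field $u$, let $w=A(v)^{-1}J(v,Dv)u$. The diffeomorphisms $\varphi_v^{-1}\varphi_{v+tw}$ have velocity $u$ at $t=0$. Hence
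\begin{equation}\label{eq:var}
\frac d{dt}\Big|_{t=0}\beta_{v+tw}U=(1-\beta_v\varpi)[u,\beta_vU].
\end{equation}
In the foliation case, the term containing $\varpi$ comes from the normalizing factor in the definition of $\beta_v$.

If $v$ is $L$-invariant, then $\varphi_v$ commutes with $L$, and $\beta_v$, $\lambda_v$, $e_v$ are $L$-invariant. If $u$ is also invariant, so is $w$. The projections $\Pi_N$ commute with $L$.

\subsection{Constants}\label{sec:const}
We fix the following.
\begin{enumerate}
\item $\varepsilon_0>0$ is so small that the above holds whenever $\norm v_{C^1}\le2\varepsilon_0$ and $\norm{\beta-\iota}_{C^0}\le\varepsilon_0$. We also require that every constant zero $\lambda_*$ of $\I$ with $|\lambda_*-\iota|\le2|\lambda_v-\iota|$ is injective with image in $\mathcal K$.
\item $\theta_0$ is the exponent in Theorem \ref{th:loj} for the polynomial $\I$ on the affine space of $L$-invariant elements of $\mathcal V$, and a closed ball about $\iota$ containing all such $\lambda_v$.
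\item $\theta$ and $\sigma$ are from Proposition \ref{po:lin}. We put
\[
\theta_1=\theta\theta_0/2,\qquad\kappa=(1+\theta_1/2)^{1/2}.
\]
Thus $\theta_1\le1/2$ and $\kappa^2\le5/4$.
\item $B_i$ are constants, given by \eqref{eq:sob}, with
\[
\norm{\Pi_Mw}_{C^{i+1}}\le B_iM^{i+d+1}\norm w\qquad(M\ge1,\ i\ge0).
\]
\end{enumerate}

\subsection{Iterative step and error estimate}

\begin{proposition}\label{po:step}
There is an integer $K_0\ge4d+6$ such that for every integer $K\ge K_0$ there is $\ell(K)$ with the following property.

Let $\norm{\beta-\iota}_{C^0}\le\varepsilon_0$. Let $M\ge M(K)$, where $M(K)$ depends only on $K$ and on an upper bound for $\norm\beta_{C^{\ell(K)}}$. Put $M'=M^{\kappa^2}$. Suppose that $v$ is $L$-invariant and
\begin{equation}\label{eq:hyp}
\norm v_{C^1}\le\varepsilon_0,\qquad\norm v_{C^{i+1}}\le B_iM^i\quad(i\ge0),\qquad\norm{e_v}\le M^{-K}.
\end{equation}
Then there is an $L$-invariant $w$ with
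\[
w=\Pi_{M'}w,\qquad\norm w\le(M')^{-K/2},\qquad\norm{e_{v+w}}\le(M')^{-K-1}.
\]
\end{proposition}

\begin{proof}
Write $e=e_v$, $\lambda=\lambda_v$ and $N=M^\kappa$. In this proof, the constants in $\lesssim$ and $O(\cdot)$ depend on $K$, on the order of the norms involved, and on finitely many derivatives of $\beta$. They do not depend on $M$ or $v$. For each $K$ only finitely many orders are used, and this determines $\ell(K)$.

\medskip
\noindent\emph{Step 1: Estimates for $e$.}
By \eqref{eq:Phi}, \eqref{eq:hyp} and the chain rule, $\norm e_i\lesssim M^i$ for all $i$. Interpolating between the orders $0$ and $iK$, we obtain
\begin{equation}\label{eq:e}
\norm e_i\lesssim M^{i+1-K},\qquad\norm e_{C^1}\lesssim M^{d+2-K}.
\end{equation}

\medskip
\noindent\emph{Step 2: An exact algebraic model.}
The left side of \eqref{eq:expand} vanishes, and $\I'_\lambda e$ has mean zero. Integrating over $X$ gives
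\[
|\I(\lambda)|\lesssim M^{2d+4-2K},\qquad\text{and then}\qquad\norm{\I'_\lambda e}\lesssim M^{2d+4-2K}.
\]
Let $\lambda_*$ be an $L$-invariant constant zero of $\I$ nearest to $\lambda$. Since $\iota$ is such a zero, $|\lambda_*-\iota|\le2|\lambda-\iota|$. Since $K\ge2d+4$, Theorem \ref{th:loj} gives
\begin{equation}\label{eq:loj}
|\lambda-\lambda_*|\lesssim M^{-\theta_0K}.
\end{equation}
Let $\delta$ be the differential associated with $\lambda_*$. By \eqref{eq:ident}, \eqref{eq:e} and \eqref{eq:loj},
\[
\norm{\delta e}\lesssim M^{2d+4-2K}+M^{2-K-\theta_0K}.
\]

\medskip
\noindent\emph{Step 3: The linear equation.}
Assume that $\theta_0K_0\ge2$, and put $p=\theta_0K/2$. The cochain $f=M^{K-1}e$ has mean zero and satisfies
\[
\norm f_i\lesssim M^i,\qquad\norm{\delta f}\lesssim M^{-p}.
\]
Apply Proposition \ref{po:lin} to a constant multiple of $f$ and rescale. We get $u:X\to\fq$ with
\begin{equation}\label{eq:u}
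\norm u_i\lesssim N^{i+\sigma}M^{1-K},\qquad\norm{e-\delta u}\lesssim N^\sigma M^{1-K-\theta_1K}.
\end{equation}
The cochain $e$ is $L$-invariant and $\delta$ commutes with $L$. Averaging over $L$, we may assume that $u$ is invariant.

\medskip
\noindent\emph{Step 4: Construction of $w$.}
Put
\[
\tilde w=A(v)^{-1}J(v,Dv)u,\qquad w=\Pi_{M'}\tilde w .
\]
By \eqref{eq:hyp}, \eqref{eq:u} and \eqref{eq:sob}, $\norm{\tilde w}_{C^i}\lesssim N^{i+\sigma+d}M^{1-K}$. Since $M'=N^\kappa$, for $i$ large in terms of $K$ we have
\begin{equation}\label{eq:ww}
\norm{w-\tilde w}_{C^1}\lesssim(M')^{-i}\norm{\tilde w}_{i+d+1}\lesssim M^{-2K}.
\end{equation}

\medskip
\noindent\emph{Step 5: The new error.}
Use Taylor's formula in \eqref{eq:Phi}, together with \eqref{eq:var} and \eqref{eq:ww}. In the $C^0$ norm,
\[
\beta_{v+w}=\beta_v+(1-\beta_v\varpi)[u,\beta_v(\cdot)]+O\big(\norm{\tilde w}_{C^1}^2+M^{-2K}\big).
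\]
By \eqref{eq:ident}, the middle term equals
\[
-\delta u+O\big(\norm u_{C^1}(\norm e_{C^1}+|\lambda-\lambda_*|)\big).
\]
Subtracting the mean does not increase the $L^2$ norm. So \eqref{eq:e}, \eqref{eq:loj} and \eqref{eq:u} give
\[
\norm{e_{v+w}}\le\norm{\beta_{v+w}-\lambda}\lesssim M^{\sigma_1-(1+\theta_1)K},\qquad
\norm w+\norm{\tilde w}_{C^1}\lesssim M^{\sigma_1-K},
\]
where $\sigma_1$ depends only on $\sigma$ and $d$.

Now fix $K_0\ge4d+6$ with $\theta_0K_0\ge2$ and $\theta_1K_0\ge2(\sigma_1+3)$. For $K\ge K_0$,
\[
M^{\sigma_1-(1+\theta_1)K}\le M^{-3}(M')^{-K}\le M^{-1}(M')^{-K-1},
\]
and
\[
M^{\sigma_1-K}\le M^{-1}(M')^{-K/2}.
\]
For $M\ge M(K)$ the factor $M^{-1}$ absorbs the constants. For such $M$ we also have $\norm e_{C^1}\le1$ and $\norm w_{C^1},\norm{\tilde w}_{C^1}\le\varepsilon_0$, as was needed for \eqref{eq:expand} and for Taylor's formula.
\end{proof}

\subsection{Convergence}
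Put $\ell=\ell(K_0)$ and assume that $\norm{\beta-\iota}_{C^\ell}\le1$. Then $M(K_0)$ can be chosen independently of $\beta$. Given $\varepsilon\in(0,\varepsilon_0]$, choose $M_0\ge M(K_0)$ so large that the sequence $M_{n+1}=M_n^{\kappa^2}$ satisfies
\[
\sum_{n\ge1}M_n^{-1}\le\min\{1,\varepsilon/B_0\}.
\]
Assume further that $\beta$ is so close to $\iota$ in $C^0$ that
\[
\norm{\beta-\iota}_{C^0}\le\varepsilon,\qquad\norm{e_0}\le M_0^{-K_0}.
\]

We construct $v_n$ and $K_n$ by induction, so that $M_n\ge M(K_n)$ and \eqref{eq:hyp} holds for $(v_n,M_n,K_n)$. Start with $v_0=0$. Given $v_n$, let $w_n$ be provided by Proposition \ref{po:step}, and put $v_{n+1}=v_n+w_n$. Set
\[
K_{n+1}=\begin{cases}K_n+1&\text{if }M_{n+1}\ge M(K_n+1),\\K_n&\text{otherwise.}\end{cases}
\]
In either case $\norm{e_{v_{n+1}}}\le M_{n+1}^{-K_{n+1}}$. Moreover,
\begin{equation}\label{eq:wn}
\norm{w_n}_{C^{i+1}}\le B_iM_{n+1}^{i+d+1-K_n/2}\le B_iM_{n+1}^{i-1}.
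\end{equation}
Summing these bounds gives
\[
\norm{v_{n+1}}_{C^{i+1}}\le B_iM_{n+1}^i,\qquad\norm{v_{n+1}}_{C^1}\le\varepsilon.
\]
This completes the induction.

Since $\beta$ is smooth, every $M(K)$ is finite. Since $M_n\to\infty$, it follows that $K_n\to\infty$. The first inequality in \eqref{eq:wn} then shows that $v_n$ converges in every $C^i$ to a smooth $L$-invariant map $v$, and $\norm v_{C^1}\le\varepsilon$.

By \eqref{eq:Phi}, $e_v=\lim e_{v_n}=0$. So $\beta_v=\lambda$ is constant and $L$-invariant, with $\I(\lambda)=0$ and $|\lambda-\iota|=O(\varepsilon)$.

In the foliation case $\h'=\lambda(\h)$ is a subalgebra normalized by $L$. The diffeomorphism $\varphi_v$ commutes with $L$ and maps $\F_{\h'}$ to the perturbed foliation. In the action case $\lambda$ is a homomorphism and $\beta=(\varphi_v)_*\lambda$. This proves Theorems \ref{th:fol} and \ref{th:act}. \qed

\section{Proof of Corollaries \ref{cor:ss} and \ref{cor:lat}}\label{sec:cor}

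\subsection{Proof of Corollary \ref{cor:ss}}
(1) A higher rank subalgebra contains an abelian plane $\fa$ whose Lyapunov functionals span $\fa^*$. Counted with multiplicity, these functionals sum to zero. Hence $\max_\chi\chi(V)\ge c|V|$ for some $c>0$, and $\norm{\Ad\exp V}\ge e^{c|V|}$. By Theorem \ref{th:decay} the plane is exponentially mixing, so Theorems \ref{th:fol} and \ref{th:act} apply.

\smallskip
(2) If $\h'=\Ad(k)\h$, then left translation by $k$ maps $\F_\h$ to $\F_{\h'}$. By Theorem \ref{th:rich} it therefore suffices to show that $H^1(\h,\g/\h)=0$. For semisimple $\h$ this is Whitehead's lemma.

Suppose that $\h$ contains a Cartan subalgebra $\mathfrak t$ of $\g$. After complexification, $\mathfrak t$ acts semisimply on cochains and trivially on cohomology. Each root occurs exactly once in $\g_\CC$, and the zero weight occurs only in $\mathfrak t_\CC$. So $\h$ and $\g/\h$ have no weight in common. Thus $\Hom(\h,\g/\h)$ has no zero weight, and $H^1(\h,\g/\h)=0$.

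\smallskip
(3) By (1), it suffices to show that every subalgebra $\h'$ near $\h$ is abelian. Let $\g=\bigoplus\g_\chi$ be the Lyapunov decomposition of $\h$. Choose $Y\in\h$ at which the functionals $\chi$ take distinct values, and choose $Y'\in\h'$ near $Y$.

Let $\g'_\chi$ be the spectral subspace of $\ad Y'$ for the eigenvalues with real part near $\chi(Y)$. It is close to $\g_\chi$, and $[\g'_0,\g'_\chi]\subset\g'_\chi$. The operator $\ad Y'|_{\h'}$ has small norm, so $\h'\subset\g'_0$. The functionals
\[
U\mapsto\mathrm{tr}(\ad U|_{\g'_\chi})
\]
therefore vanish on $[\h',\h']$. They are close to the functionals $(\dim\g_\chi)\chi$, which separate the points of $\h$ by hypothesis. So they separate the points of $\h'$, and $[\h',\h']=0$. \qed

\subsection{Proof of Corollary \ref{cor:lat}}
Put $\mathcal Y=H\backslash G$ and $L=K\cap H$. The Lie algebra $\h$ of $H$ has higher rank and is normalized by $L$. Since $G=KH$, the map
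\[
G\to(K\backslash G)\times\mathcal Y,\qquad g\mapsto(Kg,Hg),
\]
is a $\Gamma$-equivariant principal $L$-bundle.

Let $\tilde\alpha$ be a small perturbation of the standard action $\alpha$ on $\mathcal Y$. We use the usual identification of the suspensions of two nearby actions, obtained from a partition of unity on $K\backslash G$. It is a diffeomorphism $\Psi$ of $(K\backslash G)\times\mathcal Y$ that preserves the first coordinate and carries the diagonal action defined by $\alpha$ to the one defined by $\tilde\alpha$. On a compact fundamental set it is close to the identity, with as many derivatives as $\tilde\alpha$ is close to $\alpha$.

Let $P(g)\in\mathcal Y$ be the second coordinate of $\Psi(Kg,Hg)$. Then $P:G\to\mathcal Y$ is an $L$-invariant submersion that intertwines right multiplication by $\Gamma$ with $\tilde\alpha$. Each fiber of $P$ is a principal $L$-bundle over $K\backslash G$, so it is connected modulo $L$. The fibers define an $L$-invariant foliation $\F$ of $X$ that is close to $\F_\h$.

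By Theorem \ref{th:fol}, $\F=\varphi(\F_{\h'})$, where $\varphi$ commutes with $L$ and $\h'$ is normalized by $L$. As $\varphi$ is close to the identity, it lifts to a diffeomorphism $\tilde\varphi$ of $G$ that commutes with $L$ on the left and with $\Gamma$ on the right.

Let $H'_0$ be the connected subgroup with Lie algebra $\h'$, and put $H'=LH'_0$. The fibers of $P\circ\tilde\varphi$ are $L$-invariant and connected modulo $L$, and their components are cosets of $H'_0$. So the fibers are the cosets $H'g$. In particular $H'$ is closed and has Lie algebra $\h'$. The map $P\circ\tilde\varphi$ induces a diffeomorphism $H'\backslash G\to\mathcal Y$ that conjugates the standard action to $\tilde\alpha$. \qed

\begin{thebibliography}{KS97}

\bibitem[DK1]{DK1} D. Damjanovi\'c and A. Katok, Local rigidity of partially hyperbolic actions I. KAM method and $\mathbb Z^k$ actions on the torus, \emph{Ann. of Math.} 172 (2010), 1805--1858.

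\bibitem[DK2]{DK2} D. Damjanovi\'c and A. Katok, Local rigidity of partially hyperbolic actions II. The geometric method and restrictions of Weyl chamber flows on $SL(n,\RR)/\Gamma$, \emph{Int. Math. Res. Not.} (2011), 4405--4430.

\bibitem[EN]{EN} A. El Kacimi Alaoui and M. Nicolau, A class of $C^\infty$-stable foliations, \emph{Ergodic Theory Dynam. Systems} 13 (1993), 697--704.

\bibitem[FM]{FM} D. Fisher and G. Margulis, Local rigidity of affine actions of higher rank groups and lattices, \emph{Ann. of Math.} 170 (2009), 67--122.

\bibitem[Gh]{Gh} \'E. Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, \emph{Publ. Math. IH\'ES} 78 (1993), 163--185.

\bibitem[Ha]{Ha} R. S. Hamilton, Deformation theory of foliations, preprint, Cornell University, 1978.

\bibitem[Ka]{Ka} M. Kanai, A new approach to the rigidity of discrete group actions, \emph{Geom. Funct. Anal.} 6 (1996), 943--1056.

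\bibitem[KS94]{KS94} A. Katok and R. Spatzier, First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity, \emph{Publ. Math. IH\'ES} 79 (1994), 131--156.

\bibitem[KS97]{KS97} A. Katok and R. Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions, \emph{Proc. Steklov Inst. Math.} 216 (1997), 287--314.

\bibitem[KeS]{KeS} D. Kelmer and P. Sarnak, Strong spectral gaps for compact quotients of products of $PSL(2,\RR)$, \emph{J. Eur. Math. Soc.} 11 (2009), 283--313.

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, Logarithm laws for flows on homogeneous spaces, \emph{Invent. Math.} 138 (1999), 451--494.

\bibitem[\L o]{Lo} S. \L ojasiewicz, Sur le probl\`eme de la division, \emph{Studia Math.} 18 (1959), 87--136.

\bibitem[Ri]{Ri} R. W. Richardson, A rigidity theorem for subalgebras of Lie and associative algebras, \emph{Illinois J. Math.} 11 (1967), 92--110.

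\bibitem[SY]{SY} R. Spatzier and L. Yang, Exponential mixing, KAM and smooth local rigidity, arXiv:2106.01585.

\bibitem[VW]{VW} K. Vinhage and Z. J. Wang, Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method, \emph{Geom. Dedicata} 200 (2019), 385--439.

\bibitem[W1]{W1} Z. J. Wang, Local rigidity of higher rank partially hyperbolic algebraic actions, arXiv:1103.3077.

\bibitem[W2]{W2} Z. J. Wang, Local rigidity of weak or no hyperbolicity algebraic actions, arXiv:1908.10496.

\bibitem[Ze]{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, \emph{Comm. Pure Appl. Math.} 28 (1975), 91--140.

\end{thebibliography}
\end{document}
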